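\documentclass{amsart}
\usepackage{enumerate}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{sublem}{Lemma}[subsection]

\newcommand\Ac{{\mathcal A}}
\newcommand\Hc{{\mathcal H}}
\newcommand\Kc{{\mathcal K}}
\newcommand\Lc{{\mathcal L}}
\newcommand\Mcal{{\mathcal M}}
\newcommand\Vc{{\mathcal V}}
\newcommand\Ball{{\mathbb B}}
\newcommand\Cpx{{\mathbb C}}
\newcommand\Ex{{\mathbb E}}
\newcommand\Ints{{\mathbb Z}}
\newcommand\Prob{{\mathbb P}}
\newcommand\Reals{{\mathbb R}}
\newcommand\Tor{{\mathbb T}}
\newcommand\rk{\operatorname{rk}}
\newcommand\Tr{\operatorname{Tr}}

\begin{document}

\title[Triangular decomposition and random sampling]{A triangular decomposition theorem and the critical rate for completeness of random exponentials and Gabor systems}
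\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The critical rate for completeness is determined for exponentials whose frequencies form a Poisson process in $\Reals^n$ or a Bernoulli subset of $\Ints^n$. For an arbitrary finite measure $\mu$, they are almost surely complete in $L^2(\mu)$ if the rate is at least the Lebesgue measure of the set where the density of $\mu$ is positive. Otherwise they are almost surely minimal and incomplete. The critical rate is also found for Gabor systems with an arbitrary window in $L^2(\Reals^n)$ and for weighted Bergman spaces of the ball. These results are derived from a decomposition theorem: when a stationary system of vectors is put in a uniformly random order, the Gram--Schmidt process yields an orthonormal basis of its closed span, although the order is dense.
\end{abstract}


\maketitle

\section{Introduction}

Consider a nonzero finite Borel measure $\mu$ on $\Reals^n$ and the exponentials $e_x(\xi)=e^{2\pi ix\cdot\xi}$ in $L^2(\mu)$. A family of vectors is \emph{complete} if its span is dense, and \emph{minimal} if none of its members lies in the closed span of the others. If $\mu$ is the spectral measure of a stationary random field, then completeness of $(e_x)_{x\in\Lambda}$ means that the field can be recovered linearly and without error from its values on $\Lambda$; see \cite{Beutler}. When $\mu$ is Lebesgue measure on a bounded set $E$, a theorem of H.~Landau \cite{Landau67} says that stable recovery requires $\Lambda$ to have density at least $|E|$. For completeness this condition is not necessary \cite{Landau64}, and lattices show that it is not sufficient.

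The problem treated here is to find the rate that is needed when the points of $\Lambda$ are chosen independently at random. Such a set has arbitrarily large holes, so stable recovery is impossible (see \cite{BG}) and the theory of frames does not apply. In one variable, one can count zeros of entire functions. Thus the case of an interval is governed by the Beurling--Malliavin theorem \cite{BM}, applied to random sequences by Seip and Ulanovskii \cite{SU}, and the analogous problem in the Fock space of the plane was treated by Chistyakov, Lyubarskii and Pastur \cite{CLP}. In a different direction, Lyons \cite{Lyons}, Ghosh \cite{Ghosh} and Bufetov, Qiu and Shamov \cite{BQS} proved completeness at density $|E|$ for the determinantal process attached to $E$, whose points are correlated in a way that depends on $E$. As far as we know, the critical rate for independent points has not been found for general spectra in any dimension.

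Our first main result is a structure theorem for stationary systems of vectors. Let $G$ be a noncompact, second countable, unimodular locally compact group. Let $\pi$ be a projective unitary representation of $G$ on a separable Hilbert space $\Hc\ne0$, and suppose that $g\in\Hc$ is \emph{admissible}, that is,
\begin{equation}\label{eq:adm}
\int_G|\langle f,\pi(x)g\rangle|^2\,dx=\|f\|^2,\qquad(f\in\Hc).
\end{equation}
For $h\in\Hc$ and $S\subseteq G$, write $h_x=\pi(x)h$ and let $\Vc(h,S)$ be the closed span of $(h_x)_{x\in S}$. If $S$ is a stationary random set, then $\Vc=\Vc(h,S)$ has the von Neumann dimension
\begin{equation}\label{eq:dim}
\dim\Vc=\Ex\|P_\Vc g\|^2,
\end{equation}
where $P_\Vc$ is the orthogonal projection.

Let $\Lambda$ be a stationary point process on $G$, and give its points independent labels $u_x$, uniform in $[0,1)$. Put $\Vc_t=\Vc(h,\{x\in\Lambda\mid u_x<t\})$ and $P_t=P_{\Vc_t}$. We call $x\in\Lambda$ a \emph{pivot} if $h_x\notin\Vc_{u_x}$, and then we set
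$$b_x=\frac{(1-P_{u_x})h_x}{\|(1-P_{u_x})h_x\|}.$$
These vectors are orthonormal. Since the labels are dense, the nest $(\Vc_t)$ might also have a continuous part, which the $b_x$ would miss. This does not happen.

\begin{thm}\label{thm:decomp}
Let $\Lambda$ be a stationary point process of finite intensity on $G$ and let $h\in\Hc$. Then
\begin{enumerate}[{\rm (a)}]
\item\label{it:dec-a} for every $t\in[0,1]$, $\dim\Vc_t$ is the intensity of the set of pivots with label less than $t$;
\item\label{it:dec-b} almost surely, the vectors $b_x$ form an orthonormal basis of $\Vc(h,\Lambda)$;
\item\label{it:dec-c} almost surely, for every $t$, the vectors $b_x$ with $u_x<t$ form a basis of $\Vc_t$, and $\langle h_y,b_x\rangle=0$ whenever $u_y<u_x$.
\end{enumerate}
\end{thm}

Let $\Pi_t$ denote the \emph{independent sample of rate $t$}. If $G$ is not discrete, this is the Poisson process of intensity $t>0$. If $G$ is discrete, it is the set that contains each point independently with probability $t\in(0,1)$. We say that a family of vectors indexed by $G$ has \emph{critical rate} $\kappa\in[0,\infty]$ if its subfamily indexed by $\Pi_t$ has the following properties.
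\begin{enumerate}[{\rm (i)}]
\item For each $t<\kappa$, it is almost surely minimal and its closed span has infinite codimension.
\item For each $t\ge\kappa$, it is almost surely complete, and it remains so after the deletion of any finite number of vectors.
\end{enumerate}
Our next main result solves the problem stated above, including the critical case, with no assumption on the measure.

\begin{thm}\label{thm:exp}
Let $G$ be $\Reals^n$ or $\Ints^n$, and let $\mu\ne0$ be a finite Borel measure on $\Reals^n$ or $\Reals^n/\Ints^n$, respectively. Write $\mu=w(\xi)\,d\xi+\mu_s$ with $\mu_s$ singular. Then the family $(e_x)_{x\in G}$ in $L^2(\mu)$ has critical rate $|\{w>0\}|$.
\end{thm}

When $\mu$ is Lebesgue measure on a set $E$, we also obtain the mean square error of the best linear interpolation at a fixed point: it is $\max(|E|-t,0)$. Moreover, arbitrarily small random perturbations of a lattice of density $|E|$ in $\Reals^n$ are complete in $L^2(E)$, even for unbounded $E$ (Proposition~\ref{prop:lattice}). On the line, complete systems of this density for unbounded $E$ were constructed by Olevskii and Ulanovskii \cite{OU}.

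Our last main result concerns coherent states. Let $\Ball_n$ be the unit ball of $\Cpx^n$, let $dv$ be its normalized volume and let $d\iota=(1-|z|^2)^{-n-1}dv$. For $\alpha>n$, let $A^2_\alpha$ be the space of holomorphic functions in $L^2((1-|z|^2)^\alpha d\iota)$.

\begin{thm}\label{thm:gabor}
Let $n\ge1$.
\begin{enumerate}[{\rm (a)}]
\item\label{it:gabor} For every nonzero $h\in L^2(\Reals^n)$, the family of functions $y\mapsto e^{2\pi ib\cdot y}h(y-a)$, indexed by $(a,b)\in\Reals^{2n}$, has critical rate $1$.
\item\label{it:bergman} The space of functions in $A^2_\alpha$ that vanish on the Poisson process with intensity measure $t\iota$ is almost surely zero if
$$t\ge\frac{(\alpha-1)(\alpha-2)\cdots(\alpha-n)}{n!},$$
and is almost surely infinite dimensional otherwise.
\end{enumerate}
\end{thm}

For the Gaussian window and $n=1$, part \eqref{it:gabor} is the setting of \cite{CLP}. Part \eqref{it:bergman} is a counterpart, for Poisson processes and in all dimensions, of the theorem of Jones \cite{Jones} on Fuchsian orbits as zero sets in the disk.

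Several of the ideas we use have a history. Von Neumann dimension gives necessary density conditions for lattices \cite{Rieffel,Bekka}, and Jones combined it with orthogonalization along an invariant order. Independent uniform labels serve as a substitute for such an order in entropy theory \cite{Kieffer} and in the study of minimal spanning forests \cite{LPS}. Theorem~\ref{thm:decomp}\eqref{it:dec-a} is an infinite dimensional version of the area theorem for erasure channels \cite{AKB}. The plan of locating a threshold by combining an area theorem with a zero--one law is that of Kudekar et al.\ \cite{KKM} for Reed--Muller codes.

\medskip
The paper is arranged as follows. Section~\ref{sec:prelims} fixes notation and recalls standard facts, and Section~\ref{sec:strategy} outlines the arguments. The proofs occupy Sections~\ref{sec:cov}--\ref{sec:gabor}. Appendix~\ref{app:questions} lists questions that we have not settled, and Appendix~\ref{app:examples} gives two examples that limit possible extensions.

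\section{Preliminaries}\label{sec:prelims}

\subsection{Admissible vectors}\label{subsec:adm}

Throughout, $G$, $\pi$ and $g$ are as in the introduction, and
$$d=\|g\|^2=\dim\Hc.$$
The map $\pi$ is Borel and $\pi(x)\pi(y)=\sigma(x,y)\pi(xy)$ with $|\sigma(x,y)|=1$. Inner products are linear in the first variable. The identity of $G$ is $o$ and the Haar measure of $S$ is $|S|$; on a discrete group we use counting measure. We fix a relatively compact Borel set $B\subset G$ with $|B|=1$. Three examples will be needed.

\emph{Exponentials.} Let $G$ be $\Reals^n$ or $\Ints^n$, let $E$ be a subset of the dual group with $0<|E|<\infty$, and let $\pi(x)$ be multiplication by $e_x$ on $L^2(E)$. By Plancherel's theorem $g=1_E$ is admissible, and $d=|E|$.

\emph{Gabor systems.} Let $G=\Reals^{2n}$ act on $L^2(\Reals^n)$ by $\pi(a,b)f(y)=e^{2\pi ib\cdot y}f(y-a)$. Every unit vector is admissible, so $d=1$. We take $g(y)=2^{n/4}e^{-\pi|y|^2}$. Let $Q_m$ be the projection onto the span of the Hermite functions of total degree $m$, and let $W_z=\sum_{m\ge0}z^mQ_m$ for $z$ in the unit circle $\Tor$. Then $W_zg=g$, and there is a rotation $\theta_z$ of $\Reals^{2n}$ such that
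\begin{equation}\label{eq:rot}
W_z\pi(x)W_z^*\in\Tor\,\pi(\theta_zx),\qquad(x\in\Reals^{2n}).
\end{equation}
Indeed, the Bargmann transform carries $W_z$ to composition with multiplication by $z$ on $\Cpx^n$; see \cite{Folland}.

\emph{Bergman spaces.} Let $G$ be the automorphism group of $\Ball_n$, with the Haar measure that is carried to $\iota$ by $x\mapsto x(0)$. It acts projectively on $A^2_\alpha$ by weighted composition operators (see \cite{Zhu}). If $g$ is the reproducing kernel at $0$, then
\begin{equation}\label{eq:berg}
|\langle f,g_x\rangle|=|f(z)|(1-|z|^2)^{\alpha/2},\qquad z=x(0).
\end{equation}
Thus $g$ is admissible and $d=\|1\|^{-2}=\Gamma(\alpha)/(n!\,\Gamma(\alpha-n))$.

\subsection{Point processes}\label{subsec:pp}

Let $(\Omega,\Prob)$ be a standard probability space with a measure preserving Borel action of $G$. A \emph{stationary point process} is a Borel map $\omega\mapsto\Lambda_\omega$ into the locally finite subsets of $G$ such that $\Lambda_{x\omega}=x\Lambda_\omega$. Its \emph{intensity} is $\rho=\Ex\,\#(\Lambda\cap B)$, and is always assumed finite. When labels are used, they are included in $\omega$. Almost surely they are distinct. If $\Phi_x(s)\ge0$ is a measurable function of $x$, $s$, $\Lambda$ and the labels of the points other than $x$, then independence gives
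\begin{equation}\label{eq:label}
\Ex\sum_{x\in\Lambda}\Phi_x(u_x)=\int_0^1\Ex\sum_{x\in\Lambda}\Phi_x(s)\,ds.
\end{equation}

The independent sample $\Pi_t$ has intensity $t$. It is ergodic, since $G$ is noncompact and its restrictions to disjoint sets are independent. It satisfies the Mecke formula
\begin{equation}\label{eq:mecke}
\Ex\sum_{x\in\Pi_t}\Phi(x,\Pi_t\setminus\{x\})=t\int_G\Ex\,\Phi(x,\Pi_t\setminus\{x\})\,dx
\end{equation}
for measurable $\Phi\ge0$. This is immediate for discrete $G$; for Poisson processes, see Theorem~4.1 of \cite{LP}.

\begin{sublem}\label{lem:delete}
If a measurable property holds almost surely for $\Pi_t$, then almost surely it holds for every set obtained from $\Pi_t$ by deleting finitely many points.
\end{sublem}
\begin{proof}
For fixed $x$, the law of $\Pi_t\setminus\{x\}$ is absolutely continuous with respect to that of $\Pi_t$. Applying \eqref{eq:mecke} to the indicator of failure, we see that almost surely the property holds after the deletion of any one point. Now iterate.
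\end{proof}

\subsection{Mass transport}

The following form of the mass transport principle is standard; compare \cite{BS}.

\begin{sublem}\label{lem:mtp}
If $m$ is a $\sigma$-finite Borel measure on $G\times G$ that is invariant under diagonal left translations, then $m(B\times G)=m(G\times B)$.
\end{sublem}
\begin{proof}
By unimodularity, $\int1_B(zy)\,dz=\int1_B(z^{-1}x)\,dz=1$ for all $x,y$. Hence
\begin{multline*}
m(B\times G)=\iint1_B(x)1_B(zy)\,dm(x,y)\,dz\\
=\iint1_B(z^{-1}x)1_B(y)\,dm(x,y)\,dz=m(G\times B).
\end{multline*}
\end{proof}

\subsection{Affiliated operators and rank}\label{subsec:aff}

Let $\Mcal$ be a von Neumann algebra with a finite, normal, faithful trace $\tau$. The closed, densely defined operators affiliated to $\Mcal$ form a $*$-algebra, and none of them is a proper extension of another. The \emph{rank} $\rk A$ of such an operator is the trace of the projection onto $(\ker A)^\perp$. By the polar decomposition, it is also the trace of the projection onto the closure of the range of $A$.

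We write $\Lc_2(\Mcal,\tau)$ for the affiliated operators with $\|A\|_2^2=\tau(A^*A)<\infty$; the algebra $\Mcal$ is dense in this space. Let $s_A$ be the singular value function of $A$ on $(0,\tau(1))$. From $|\tau(A_1^*A_2)|\le\int s_{A_1}s_{A_2}$ (see \cite{FK}) we get $\|s_{A_1}-s_{A_2}\|_2\le\|A_1-A_2\|_2$. Set
$$L(A)=\tau(\log(1+A^*A))=\int_0^{\tau(1)}\log(1+s_A(r)^2)\,dr.$$
This is the logarithm of the Fuglede--Kadison determinant of $1+A^*A$. Since $s\mapsto\log(1+s^2)$ is $1$-Lipschitz, we have
\begin{equation}\label{eq:Llip}
|L(A_1)-L(A_2)|\le\tau(1)^{1/2}\|A_1-A_2\|_2.
\end{equation}

\section{Strategy of the proofs}\label{sec:strategy}

The proof of Theorem~\ref{thm:decomp} has three stages.
\begin{enumerate}[{\rm (a)}]
\item Express the dimension of the span of a stationary system through the range of its analysis operator in $\ell^2(\Lambda)$. This operator is unbounded in general. See Section~\ref{sec:cov}.
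\item Apply this to the increment $\Vc_t\ominus\Vc_s$. As $t$ decreases to $s$, the points with labels in $[s,t)$ become sparse, and each one whose vector is not already in $\Vc_s$ contributes a full dimension. This gives the derivative of $\dim\Vc_t$.
\item Integrate. The pivots account for the whole dimension, so nothing is left for a continuous part. The last two stages are carried out in Section~\ref{sec:decomp}.
\end{enumerate}

For independent samples, the outcome is that $\dim\Vc(h,\Pi_t)$ is the integral of the probability $q(t)$ that one more vector enlarges the span. It remains to show that $q$ takes only the values $0$ and $1$. This is easy when the functions $x\mapsto\langle f,h_x\rangle$ are analytic (Section~\ref{sec:indep}). On $\Ints^n$, we show instead that one more zero can be imposed at the price of an arbitrarily small enlargement of the spectrum (Section~\ref{sec:exp}). For an arbitrary Gabor window, we use subharmonicity of the determinant to compare the window with the lowest term of its Hermite expansion (Section~\ref{sec:gabor}).

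\section{Covariant random operators}\label{sec:cov}

Fix a stationary point process $\Lambda$ of intensity $\rho$. The construction of the trace below is the usual one for covariant random operators; compare Section~5 of \cite{AL}.

Let $\Kc_\omega=\Hc\oplus\ell^2(\Lambda_\omega)$. For $y\in G$, let $U_\omega(y):\Kc_\omega\to\Kc_{y\omega}$ act as $\pi(y)$ on $\Hc$ and by $\delta_x\mapsto\sigma(y,x)\delta_{yx}$ on $\ell^2(\Lambda_\omega)$. These maps define a unitary $U(y)$ on $\int^\oplus_\Omega\Kc_\omega\,d\Prob(\omega)$. Let $\Mcal$ be the commutant of $L^\infty(\Omega)$ together with all the $U(y)$. It is the von Neumann algebra of essentially bounded measurable fields $(A_\omega)$ such that, for each $y$, we have $A_{y\omega}=U_\omega(y)A_\omega U_\omega(y)^*$ almost surely.

For a Borel set $S\subseteq G$, put
$$F(S)=\Big(\int_S\langle\,\cdot\,,g_y\rangle g_y\,dy\Big)\oplus1_{\Lambda\cap S}.$$
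By \eqref{eq:adm}, $F(G)=1$. For positive $A\in\Mcal$, the measure $S\mapsto\Ex\Tr(AF(S))$ is left invariant and is at most $\|A\|(d+\rho)|S|$. Hence it equals $\tau(A)|S|$, where
\begin{equation}\label{eq:tau}
\tau(A)=\Ex\langle Ag,g\rangle+\Ex\sum_{x\in\Lambda\cap B}\langle A\delta_x,\delta_x\rangle.
\end{equation}

\begin{lem}\label{lem:trace}
The functional $\tau$ is a finite, normal, faithful trace on $\Mcal$.
\end{lem}
\begin{proof}
Finiteness and normality are clear. If $\tau(A^*A)=0$, then $AF(S)^{1/2}=0$ for every compact $S$. Letting $S$ increase to $G$ gives $A=0$.

For $A\in\Mcal$, the formula $m(S\times S')=\Ex\Tr(A^*F(S')AF(S))$ defines a diagonally invariant measure on $G\times G$. Explicitly, it is obtained by integrating and summing the squared moduli of the matrix coefficients of $A$ between the vectors $g_y$ and $\delta_x$. We have $m(S\times G)=\tau(A^*A)|S|$ and $m(G\times S)=\tau(AA^*)|S|$. Now apply Lemma~\ref{lem:mtp}.
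\end{proof}

Thus \eqref{eq:dim} reads $\dim\Vc=\tau(P_\Vc)$. By faithfulness, two nested covariant subspaces of the same dimension coincide almost surely.

A \emph{covariant family} is a uniformly bounded, measurable family of vectors $v_x(\omega)\in\Hc$, for $x\in\Lambda_\omega$, such that $\pi(y)v_x(\omega)=\sigma(y,x)v_{yx}(y\omega)$. An example is $v_x=h_x$. Its \emph{analysis operator} is
$$Cf=(\langle f,v_x\rangle)_{x\in\Lambda},$$
defined for all $f\in\Hc$ such that the right hand side lies in $\ell^2(\Lambda)$. We extend it by zero on the second summand of $\Kc_\omega$.

\begin{lem}\label{lem:analysis}
Let $(v_x)$ be a covariant family with closed span $\Vc$ and analysis operator $C$.
\begin{enumerate}[{\rm (a)}]
\item\label{it:an-a} Almost surely, $C$ is closed and densely defined. It belongs to $\Lc_2(\Mcal,\tau)$, and $\|C\|_2^2=\Ex\sum_{x\in\Lambda\cap B}\|v_x\|^2$.
\item\label{it:an-b} If $R$ is the projection onto the closure of the range of $C$, then
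$$\dim\Vc=\rk C=\Ex\sum_{x\in\Lambda\cap B}\|R\delta_x\|^2.$$
In particular, $\dim\Vc\le\min(\rho,d)$.
\end{enumerate}
\end{lem}
\begin{proof}
Closedness is immediate from the definition. Apply Lemma~\ref{lem:mtp} to
$$m(S\times S')=\Ex\int_S\sum_{x\in\Lambda\cap S'}|\langle g_y,v_x\rangle|^2\,dy.$$
By stationarity, $\Ex\sum_{x\in\Lambda}|\langle g_y,v_x\rangle|^2$ does not depend on $y$, so it equals $m(B\times G)$. By \eqref{eq:adm}, $m(G\times B)=\Ex\sum_{x\in\Lambda\cap B}\|v_x\|^2<\infty$. Therefore, almost surely, $g_y$ lies in the domain of $C$ for almost every $y$. By \eqref{eq:adm} again, these vectors span a dense subspace.

The direct integral of the operators $C_\omega$ is closed and densely defined \cite{Nussbaum}. It commutes with the unitaries of $L^\infty(\Omega)$ and with every $U(y)$, so it is affiliated to $\Mcal$. By \eqref{eq:tau} and monotone convergence, $\tau(C^*C)=\Ex\|Cg\|^2$. This proves \eqref{it:an-a}.

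Since $(\ker C)^\perp=\Vc$, we have $\dim\Vc=\rk C=\tau(R)$. Together with \eqref{eq:tau}, this proves \eqref{it:an-b}.
\end{proof}

We write $C_h$ for the analysis operator of $(h_x)_{x\in\Lambda}$. The operator $C_{h+h'}$ is a closed affiliated extension of $C_h+C_{h'}$, so the two agree in the algebra of affiliated operators. Consequently,
\begin{equation}\label{eq:linear}
h\mapsto C_h^*\ \text{ is linear from $\Hc$ to $\Lc_2(\Mcal,\tau)$, and }\ \|C_h^*\|_2^2=\rho\|h\|^2.
\end{equation}

\begin{cor}\label{cor:compress}
If $Q$ is a projection on $\Hc$ that commutes with $\pi$, then $\dim\Vc(Qh,\Lambda)\le\dim\Vc(h,\Lambda)$.
\end{cor}
\begin{proof}
We have $C_{Qh}f=C_hQf$, so the range of $C_{Qh}$ is contained in that of $C_h$.
\end{proof}

\section{Proof of the decomposition theorem}\label{sec:decomp}

In this section $\Lambda$ carries its labels and $h\in\Hc$ is fixed. For $x\in\Lambda$ and $s\in[0,1]$, let
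$$\Vc_s^x=\Vc(h,\{y\in\Lambda\setminus\{x\}\mid u_y<s\}),\qquad
\phi(s)=\Ex\,\#\{x\in\Lambda\cap B\mid h_x\notin\Vc_s^x\}.$$
The space $\Vc^x_s$ does not depend on the label of $x$, and it equals $\Vc_s$ when $u_x\ge s$. The function $\phi$ is nonincreasing and bounded by $\rho$.

\begin{lem}\label{lem:witness}
Fix $s\in[0,1)$. Almost surely, for every $x\in\Lambda$ with $h_x\notin\Vc_s^x$ there is $f\in\Hc$ such that
$$f\perp\Vc_s^x,\qquad\langle f,h_x\rangle\ne0,\qquad\sum_{y\in\Lambda}|\langle f,h_y\rangle|^2<\infty.$$
\end{lem}
\begin{proof}
By Lemma~\ref{lem:analysis}\eqref{it:an-a}, the analysis operator of the covariant family $v_y=(1-P_s)h_y$ almost surely has dense domain. If $u_x\ge s$ and $h_x\notin\Vc_s^x$, then $v_x\ne0$. Choose $f_0$ in the domain with $\langle f_0,v_x\rangle\ne0$, and take $f=(1-P_s)f_0$.

Thus, almost surely, the assertion fails at no point with $u_x\ge s$. Whether it fails at $x$ does not depend on $u_x$. By \eqref{eq:label}, the expected number of points at which it fails, multiplied by $1-s$, is therefore zero.
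\end{proof}

\begin{prop}\label{prop:derivative}
For every $t\in[0,1]$, we have $\dim\Vc_t=\int_0^t\phi(s)\,ds$.
\end{prop}
\begin{proof}
\emph{Step 1. A formula for the increment.}
Fix $0\le s<t\le1$. For $x\in\Lambda$, let
$$S_x(s,t)=\{x\}\cup\{y\in\Lambda\setminus\{x\}\mid s\le u_y<t\}$$
and
$$r_x(s,t)=\sup_f\frac{|\langle f,h_x\rangle|^2}{\sum_{y\in S_x(s,t)}|\langle f,h_y\rangle|^2}.$$
The supremum is over all $f\perp\Vc_s^x$ for which the denominator is finite and nonzero, and it is $0$ if there is no such $f$. Then $0\le r_x(s,t)\le1$, and $r_x(s,t)$ does not depend on $u_x$.

The covariant family $v_y=1_{[s,t)}(u_y)(1-P_s)h_y$ spans $\Vc_t\ominus\Vc_s$. Let $R$ be as in Lemma~\ref{lem:analysis}\eqref{it:an-b} for this family. The number $\|R\delta_x\|^2$ is the supremum of $|\eta(x)|^2/\|\eta\|^2$ over the nonzero $\eta$ in the range of the analysis operator. Hence
$$\|R\delta_x\|^2=1_{[s,t)}(u_x)\,r_x(s,t).$$
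From Lemma~\ref{lem:analysis}\eqref{it:an-b} and \eqref{eq:label}, we get
\begin{equation}\label{eq:increment}
\dim\Vc_t-\dim\Vc_s=(t-s)\,\Ex\sum_{x\in\Lambda\cap B}r_x(s,t).
\end{equation}
In particular, $t\mapsto\dim\Vc_t$ is Lipschitz with constant $\rho$.

\smallskip\noindent
\emph{Step 2. The limit as $t$ decreases to $s$.}
Fix $s\in[0,1)$. If $h_x\in\Vc_s^x$, then $r_x(s,t)=0$. Otherwise, take $f$ from Lemma~\ref{lem:witness}. Almost surely no label equals $s$, so the sets $S_x(s,t)$ decrease to $\{x\}$. Since the coefficients of $f$ are square summable,
$$\lim_{t\downarrow s}\sum_{y\in S_x(s,t)}|\langle f,h_y\rangle|^2=|\langle f,h_x\rangle|^2,$$
and so $r_x(s,t)\to1$. Dominated convergence in \eqref{eq:increment} shows that $t\mapsto\dim\Vc_t$ has right derivative $\phi(s)$ at $s$. This function is Lipschitz and vanishes at $0$, so it is the integral of $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
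A point $x$ is a pivot exactly when $h_x\notin\Vc^x_{u_x}$. By \eqref{eq:label}, the pivots with label less than $t$ have intensity $\int_0^t\phi(s)\,ds$. So \eqref{it:dec-a} is Proposition~\ref{prop:derivative}.

For a pivot $x$, the vector $b_x$ belongs to $\Vc_t$ if $t>u_x$ and is orthogonal to $\Vc_t$ if $t\le u_x$. As the labels are distinct, the $b_x$ are orthonormal. Put $b_x=0$ at the other points of $\Lambda$. This gives a covariant family, and the range of its analysis operator is the $\ell^2$-space of the set of pivots. By Lemma~\ref{lem:analysis}\eqref{it:an-b} and by \eqref{it:dec-a} with $t=1$, its closed span has the same dimension as $\Vc(h,\Lambda)$. The two spaces are nested, so they coincide almost surely. This proves \eqref{it:dec-b}, and \eqref{it:dec-c} follows from the first sentence of this paragraph.
\end{proof}

\section{Independent samples}\label{sec:indep}

For $h\in\Hc$, define
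$$D_h(t)=\dim\Vc(h,\Pi_t),\qquad q_h(t)=\Prob\big(h\notin\Vc(h,\Pi_t\setminus\{o\})\big).$$
The function $q_h$ is nonincreasing. By stationarity, $q_h(t)=\Prob(h_x\notin\Vc(h,\Pi_t\setminus\{x\}))$ for every $x\in G$.

\begin{prop}\label{prop:area}
We have $D_h(t)=\int_0^tq_h(s)\,ds$. If $G$ is discrete, then also $\int_0^1q_g(s)\,ds=d$.
\end{prop}
\begin{proof}
If $G$ is discrete, apply Proposition~\ref{prop:derivative} to $\Lambda=G$. Then $\phi=q_h$, and $\Vc_1=\Hc$ when $h=g$. If $G$ is not discrete, apply it to $\Lambda=\Pi_t$. The points with label less than $s$ form a copy of $\Pi_{st}$, and the Mecke formula for the labelled Poisson process gives $\phi(s)=t\,q_h(st)$.
\end{proof}

\begin{cor}\label{cor:criterion}
If $D_h(t)=\min(t,d)$ for all $t$, then $(h_x)_{x\in G}$ has critical rate $d$.
\end{cor}
\begin{proof}
If $t\ge d$, then $\Vc(h,\Pi_t)=\Hc$ almost surely, because $\tau$ is faithful. Lemma~\ref{lem:delete} allows us to delete finitely many points.

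By Proposition~\ref{prop:area} and monotonicity, $q_h(t)=1$ for every $t<d$. For such $t$, \eqref{eq:mecke} shows that the expected number of $x\in\Pi_t$ with $h_x\in\Vc(h,\Pi_t\setminus\{x\})$ is zero. So the family is almost surely minimal. Finally, take a rate $t'\in(t,d)$ and realize $\Pi_t\subset\Pi_{t'}$ by means of labels. The larger family is minimal and has infinitely many additional members. Hence $\Vc(h,\Pi_t)$ has infinite codimension.
\end{proof}

We call $h$ \emph{nonvanishing} if, for every nonzero $f\in\Hc$, we have $\langle f,h_x\rangle\ne0$ for almost every $x\in G$.

\begin{prop}\label{prop:nonvanishing}
If $G$ is not discrete and $h$ is nonvanishing, then $D_h(t)=\min(t,d)$ for all $t$.
\end{prop}
\begin{proof}
Write $\Vc=\Vc(h,\Pi_t)$. Whenever $\Vc\ne\Hc$, we have $h_x\notin\Vc$ for almost every $x$. A fixed point almost surely does not belong to $\Pi_t$, so Fubini's theorem gives
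$$q_h(t)=\int_B\Prob(h_x\notin\Vc)\,dx=\Prob(\Vc\ne\Hc).$$
By ergodicity, this probability is $0$ or $1$. Thus $q_h(t)=1$ as long as $D_h(t)<d$. Now use Proposition~\ref{prop:area}.
\end{proof}

\section{Completeness of random exponentials}\label{sec:exp}

In this section $G$ is $\Reals^n$ or $\Ints^n$. For the representation on $L^2(E)$ with $h=g=1_E$, we write $D_E$ and $q_E$ in place of $D_h$ and $q_h$. We put $\hat f(x)=\int f\overline{e_x}\,d\xi$.

\begin{prop}\label{prop:compact}
If $E$ is compact and $|E|>0$, then $D_E(t)=\min(t,|E|)$ for all $t$.
\end{prop}
\begin{proof}
If $G=\Reals^n$, then $\hat f$ is real analytic for each $f\in L^2(E)$, and Proposition~\ref{prop:nonvanishing} applies.

Let $G=\Ints^n$. Let $\Ac_E$ be the set of all $S\subseteq\Ints^n\setminus\{0\}$ for which some $f\in L^2(E)$ satisfies $\hat f|_S=0$ and $\hat f(0)\ne0$. If $\Prob_t$ is the law of $\Pi_t\setminus\{0\}$, then $q_E(t)=\Prob_t(\Ac_E)$. Let $E_j$ be the closed $1/j$-neighborhood of $E$ and put
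$$\Ac_\infty=\bigcap_{j\ge1}\Ac_{E_j}\supseteq\Ac_E.$$

\smallskip\noindent
\emph{Step 1. For almost every $t$, we have $\Prob_t(\Ac_\infty\setminus\Ac_E)=0$.}
By Proposition~\ref{prop:area},
$$\int_0^1\Prob_t(\Ac_\infty\setminus\Ac_E)\,dt\le\int_0^1(q_{E_j}(t)-q_E(t))\,dt=|E_j|-|E|.$$
The right hand side tends to $0$, since $E$ is compact.

\smallskip\noindent
\emph{Step 2. If $S\in\Ac_E$ and $y\ne0$, then $S\cup\{y\}\in\Ac_\infty$.}
Take $f$ as in the definition of $\Ac_E$. Given $j$, choose $\theta\in\Reals^n$ with $|\theta|<1/j$ and $\theta\cdot y\notin\Ints$. The function
$$f_1(\xi)=f(\xi)-e^{-2\pi i\theta\cdot y}f(\xi+\theta)$$
belongs to $L^2(E_j)$, and $\hat f_1(x)=(1-e^{2\pi i\theta\cdot(x-y)})\hat f(x)$. This vanishes on $S\cup\{y\}$ and does not vanish at $0$.

\smallskip\noindent
\emph{Step 3. Conclusion.}
Fix $t\in(0,1)$ as in Step~1, and let $S$ have law $\Prob_t$. For $y\ne0$, the law of $S\cup\{y\}$ is absolutely continuous with respect to $\Prob_t$. By Step~2, almost surely $S\in\Ac_E$ implies $S\cup\{y\}\in\Ac_E$. The reverse implication is trivial. So the indicator of $\Ac_E$ is almost surely unaffected by any single coordinate, and hence by any finite set of coordinates. By Kolmogorov's zero--one law, $q_E(t)\in\{0,1\}$.

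The function $q_E$ is nonincreasing and has integral $|E|$. It therefore agrees almost everywhere with the indicator of $(0,|E|)$, and Proposition~\ref{prop:area} gives the result.
\end{proof}

\begin{cor}\label{cor:weight}
Let $0<|E|<\infty$ and let $h\in L^2(E)$ be nonzero almost everywhere. Then $D_h(t)=\min(t,|E|)$ for all $t$.
\end{cor}
\begin{proof}
Choose compact sets $K\subseteq E$, with $|K|$ arbitrarily close to $|E|$, on which $h$ and $1/h$ are bounded. The operators $C_{1_Kh}$ and $C_{1_K}$ have the same range. By Corollary~\ref{cor:compress}, Lemma~\ref{lem:analysis}\eqref{it:an-b} and Proposition~\ref{prop:compact},
$$D_h(t)\ge D_{1_Kh}(t)=D_K(t)=\min(t,|K|).$$
The upper bound is in Lemma~\ref{lem:analysis}\eqref{it:an-b}.
\end{proof}

Taking $h=1_E$ and recalling \eqref{eq:dim}, we obtain the formula for the interpolation error:
$$\Ex\operatorname{dist}\big(1_E,\Vc(1_E,\Pi_t)\big)^2=\max(|E|-t,0).$$

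We next treat the singular part of the measure.

\begin{lem}\label{lem:singular}
Let $\mu$ be as in Theorem~\ref{thm:exp}. For every rate $t$, the closed span of $(e_x)_{x\in\Pi_t}$ in $L^2(\mu)$ almost surely contains $L^2(\mu_s)$.
\end{lem}
\begin{proof}
Take $\Omega$ to be the space of configurations, with the law of $\Pi_t$. Let $Q_\omega$ be the projection onto the orthogonal complement of the span. If $M_x$ is multiplication by $e_x$, then $Q_{\omega+x}=M_xQ_\omega M_x^*$. Let $L^2_0(\Omega)$ be the space of functions of mean zero, and let $(T_x\Phi)(\omega)=\Phi(\omega-x)$. The bounded operator
$$J:L^2(\mu)\to L^2_0(\Omega)\otimes L^2(\mu),\qquad(Jf)(\omega)=Q_\omega f-\Ex Qf,$$
satisfies $JM_x=(T_x\otimes M_x)J$.

The representation $T\otimes M$ has absolutely continuous spectrum. Indeed, if $\Phi\in L^2_0(\Omega)$ depends only on the points in a bounded set, then $x\mapsto\langle T_x\Phi,\Phi\rangle\langle M_xf,f\rangle$ has compact support. So the spectral measure of $\Phi\otimes f$ is absolutely continuous, and such vectors span a dense subspace.

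Let $f\in L^2(\mu_s)$. The spectral measure of $Jf$ is singular, because that of $f$ is. Hence $Jf=0$, which means that $Q_\omega f$ is almost surely equal to a nonrandom vector $f_0$. Then $\langle f_0,e_x\rangle=0$ for all $x\in\Pi_t$, almost surely. By \eqref{eq:mecke}, the continuous function $x\mapsto\langle f_0,e_x\rangle$ vanishes almost everywhere on $G$, so $f_0=0$. To finish, let $f$ run through a countable dense subset of $L^2(\mu_s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Let $E=\{w>0\}$. Suppose first that $t<|E|$. Choose a compact set $K\subseteq E$, with $|K|>t$ and $\mu_s(K)=0$, on which $w$ and $1/w$ are bounded. Restriction is a bounded surjection from $L^2(\mu)$ onto $L^2(K)$. By Proposition~\ref{prop:compact} and Corollary~\ref{cor:criterion}, the image of $(e_x)_{x\in\Pi_t}$ is almost surely minimal, with closed span of infinite codimension. Both properties pass back to the original family.

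Suppose now that $t\ge|E|$. By Lemma~\ref{lem:singular}, almost surely every vector orthogonal to $(e_x)_{x\in\Pi_t}$ lies in $L^2(w\,d\xi)$. If $|E|=0$, this space is zero. Otherwise, multiplication by $h=\sqrt w$ maps it unitarily onto $L^2(E)$ and sends $e_x$ to $h_x$. By Corollary~\ref{cor:weight}, the family $(h_x)_{x\in\Pi_t}$ is almost surely complete there. This proves completeness in $L^2(\mu)$, and Lemma~\ref{lem:delete} handles the deletion of finitely many points.
\end{proof}

The dimension count also gives the statement about lattices mentioned in the introduction. If the perturbations are bounded by a small constant, the resulting set is uniformly discrete.

\begin{prop}\label{prop:lattice}
Let $\Gamma\subset\Reals^n$ be a lattice of density $\rho$ and let $(\zeta_\gamma)_{\gamma\in\Gamma}$ be independent random vectors with a common absolutely continuous law. Let $0<|E|<\infty$. Then $(e_{\gamma+\zeta_\gamma})_{\gamma\in\Gamma}$ is almost surely complete in $L^2(E)$ if $\rho\ge|E|$, and almost surely incomplete otherwise.
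\end{prop}
\begin{proof}
Completeness is unaffected by a common translation of the frequencies. So it has probability $0$ or $1$, by ergodicity of the Bernoulli shift of $\Gamma$. After an independent translation that is uniform modulo $\Gamma$, the frequencies form a stationary point process $\Lambda$ of intensity $\rho$. If $\rho<|E|$, Lemma~\ref{lem:analysis}\eqref{it:an-b} rules out completeness.

Let $\rho\ge|E|$ and let $K\subseteq E$ be compact, with $|K|>0$. Suppose the family is almost surely incomplete in $L^2(K)$. Condition on all the perturbations except $\zeta_\gamma$, and choose $f\ne0$ in $L^2(K)$ orthogonal to all the other exponentials. Since $\hat f$ is analytic, $\hat f(\gamma+\zeta_\gamma)\ne0$ almost surely. Thus the family is almost surely minimal, and the range of its analysis operator contains every $\delta_x$. This gives $\rho=\dim\Vc(1_K,\Lambda)<|K|$, a contradiction. Hence $\dim\Vc(1_K,\Lambda)=|K|$ for all such $K$, and Corollary~\ref{cor:compress} yields $\dim\Vc(1_E,\Lambda)=|E|$.
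\end{proof}

\section{Gabor systems and Bergman spaces}\label{sec:gabor}

A general window need not be nonvanishing; a compactly supported one is not. We get around this with the following inequality for ranks. It rests on the subharmonicity of the Fuglede--Kadison determinant, due to L.~Brown \cite{Brown}. We include the computation in the form we need.

\begin{lem}\label{lem:jensen}
Let $(\Mcal,\tau)$ be as in \S\ref{subsec:aff}. Suppose that $A(z)=\sum_{m\ge0}z^mA_m$ converges in $\Lc_2(\Mcal,\tau)$, uniformly for $|z|\le1$. Then
$$\rk A(0)\le\frac1{2\pi}\int_0^{2\pi}\rk A(e^{is})\,ds.$$
\end{lem}
\begin{proof}
Suppose first that $A$ is a polynomial with coefficients in $\Mcal$, and write $A'$ for its derivative. Then $\partial_zL(A)=\tau((1+A^*A)^{-1}A^*A')$. Using $1-A(1+A^*A)^{-1}A^*=(1+AA^*)^{-1}$, we find
$$\partial_{\bar z}\partial_zL(A)=\tau\big((1+A^*A)^{-1}(A')^*(1+AA^*)^{-1}A'\big)\ge0.$$
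So $z\mapsto L(A(z))$ is subharmonic. Applying this to $\lambda^{1/2}A$ for $\lambda>0$, we get
\begin{equation}\label{eq:submean}
L(\lambda^{1/2}A(0))\le\frac1{2\pi}\int_0^{2\pi}L(\lambda^{1/2}A(e^{is}))\,ds.
\end{equation}
A general $A$ is a uniform $\|\cdot\|_2$-limit of such polynomials. By \eqref{eq:Llip}, it satisfies \eqref{eq:submean} as well.

For $r\ge0$ and $\lambda\ge e$, we have $0\le\log(1+\lambda r)/\log\lambda\le1+r$. As $\lambda\to\infty$, this quotient tends to $1$ if $r>0$, and it is $0$ if $r=0$. Hence, for every $X\in\Lc_2(\Mcal,\tau)$,
$$\frac{L(\lambda^{1/2}X)}{\log\lambda}\le\tau(1)+\|X\|_2^2,\qquad
\lim_{\lambda\to\infty}\frac{L(\lambda^{1/2}X)}{\log\lambda}=\rk X.$$
Divide \eqref{eq:submean} by $\log\lambda$ and use dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gabor}]
We first prove \eqref{it:gabor}. Fix $t>0$, and let $(\Mcal,\tau)$ be the algebra of Section~\ref{sec:cov} for $\Lambda=\Pi_t$. By \eqref{eq:rot},
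$$\Vc(W_zh,\theta_z\Pi_t)=W_z\Vc(h,\Pi_t),\qquad(z\in\Tor).$$
The process $\theta_z\Pi_t$ has the same law as $\Pi_t$, and $W_z$ fixes $g$. From \eqref{eq:dim}, we conclude that
\begin{equation}\label{eq:rotinv}
D_{W_zh}(t)=D_h(t),\qquad(z\in\Tor).
\end{equation}

Let $k$ be the least integer with $Q_kh\ne0$, and put
$$h(z)=\sum_{m\ge k}z^{m-k}Q_mh,\qquad(|z|\le1).$$
The terms are orthogonal, so the series converges uniformly in $L^2(\Reals^n)$. By \eqref{eq:linear}, Lemma~\ref{lem:jensen} applies to $A(z)=C_{h(z)}^*$. By Lemma~\ref{lem:analysis}\eqref{it:an-b}, $\rk A(z)=D_{h(z)}(t)$. On the unit circle, $h(z)=z^{-k}W_zh$. Using \eqref{eq:rotinv}, we obtain
$$D_{Q_kh}(t)\le D_h(t).$$

The function $Q_kh$ is a polynomial times a Gaussian. For $f\in L^2(\Reals^n)$, the function $x\mapsto\langle f,\pi(x)Q_kh\rangle$ is therefore real analytic on $\Reals^{2n}$. Its $L^2$-norm is $\|f\|\,\|Q_kh\|$, so it is not identically zero when $f\ne0$. Thus $Q_kh$ is nonvanishing. By Proposition~\ref{prop:nonvanishing} and Lemma~\ref{lem:analysis}\eqref{it:an-b},
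$$\min(t,1)=D_{Q_kh}(t)\le D_h(t)\le\min(t,1).$$
Now \eqref{it:gabor} follows from Corollary~\ref{cor:criterion}.

For \eqref{it:bergman}, use the third example of \S\ref{subsec:adm}. The zero set of a nonzero holomorphic function has measure zero, so $g$ is nonvanishing by \eqref{eq:berg}. By Proposition~\ref{prop:nonvanishing} and Corollary~\ref{cor:criterion}, the family $(g_x)$ has critical rate $d=(\alpha-1)\cdots(\alpha-n)/n!$. The image of $\Pi_t$ under $x\mapsto x(0)$ is the Poisson process with intensity measure $t\iota$, and $\Vc(g,\Pi_t)^\perp$ is the space of functions that vanish on it.
\end{proof}

\appendix

\section{Other groups, and the size of the diagonal}\label{app:questions}

The proof of Theorem~\ref{thm:gabor}\eqref{it:gabor} uses a circle of symmetries whose weights on $\Hc$ are bounded below. A general square integrable representation need not have one. Proposition~\ref{prop:nonvanishing} still covers its nonvanishing vectors, but we have no argument for the others.

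\begin{ques}
Let $\pi$ be an irreducible, square integrable projective representation of a noncompact, connected, unimodular Lie group. Does $(\pi(x)h)_{x\in G}$ have critical rate equal to the formal degree for every $h\ne0$?
\end{ques}

Our proofs count the nonzero diagonal entries $\langle h_x,b_x\rangle$ of the triangular form, but give no lower bound for their size. Such a bound would quantify the instability of recovery from independent samples.

\begin{ques}
Let $\Hc=L^2(E)$ with $E\subset\Reals^n$, let $h=1_E$ and let $\Lambda=\Pi_t$ with $t<|E|$. For which sets $E$ is $\Ex\sum_{x\in\Lambda\cap B}\log\langle h_x,b_x\rangle$ finite?
\end{ques}

\section{Two examples}\label{app:examples}

The order given by independent labels in Theorem~\ref{thm:decomp} cannot be replaced by an arbitrary invariant order.

\begin{prop}
Let $G=\Lambda=\Ints$, with its usual order, and let $h=1_E\in L^2(E)$ with $0<|E|<1$. Then every $h_x$ lies in the closed span of its predecessors.
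\end{prop}
\begin{proof}
If $f\in L^2(E)$ is orthogonal to $e_y$ for all $y<x$, then $e_{-x}f$ belongs to the Hardy space $H^2$ and vanishes on a set of positive measure. By the theorem of F.\ and M.\ Riesz, $f=0$.
\end{proof}

Also, Proposition~\ref{prop:area} alone does not imply that a critical rate exists.

\begin{prop}
Let $G=\Ints\times\Tor$, with $|\{0\}\times\Tor|=1$, act on $\ell^2(\Ints)$ through translations by $\Ints$, and let $h=g=\delta_0$. For every $t>0$, the family $(h_x)_{x\in\Pi_t}$ is almost surely neither complete nor minimal.
\end{prop}
\begin{proof}
The numbers of occurrences of the basis vectors are independent Poisson variables of mean $t$. Almost surely, some basis vector is missing and some other one is repeated.
\end{proof}

In this example $q_h(t)=e^{-t}$, whose integral over $(0,\infty)$ is $d=1$.

\end{document}
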